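\documentclass[a4paper,12pt]{amsproc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{url,hyperref}
\hypersetup{citecolor=blue, linkcolor=blue, colorlinks=true}

\newcommand{\Cay}[2]{{\rm Cay}(#1,#2)}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Optimal redundancy of storage codes on triangle-free graphs]{The Optimal Redundancy of Storage Codes on Triangle-Free Graphs is $N^{1/2+o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \textit{storage code} on a graph with $N$ vertices assigns symbols to the vertices so that every symbol is determined by the symbols on its neighbors. Deng, Huang, Weng and Xiang proved that the BCH family of storage codes on triangle-free graphs has rate $1-O(N^{-0.114})$, and the best rate known for any triangle-free family is $1-O(N^{-1/4})$. In this paper, we construct connected triangle-free graphs of every large order $N$ that carry storage codes of rate $1-N^{-1/2+o(1)}$. The exponent $1/2$ is best possible, over every alphabet and also for nonlinear codes. A variant of the construction attains this exponent with the parity-check matrix $A+I$ over every field. We also give triangle-free Cayley graphs on binary vector spaces whose codes have rate at least $1-3N^{-1/3}$.
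\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

All graphs in this paper are finite and simple. We write $A(\Gamma)$ for the adjacency matrix of a graph $\Gamma$ and $\alpha(\Gamma)$ for the largest size of an independent set in $\Gamma$.

Let $\Gamma$ have $N$ vertices, and let $C$ be a nonempty set of words over an alphabet of size $Q\geq 2$, with one coordinate for each vertex. Then $C$ is a \textit{storage code} on $\Gamma$ if, for every vertex $v$, the entry $c_v$ of a codeword is a function of its entries on the neighbors of $v$. The notion is due to Mazumdar \cite{Maz} and to Shanmugam and Dimakis \cite{SD}, and it also appears in the study of guessing games \cite{CDR,CM}. The \textit{rate} of $C$ is $R(C)=(\log_Q|C|)/N$, and its \textit{redundancy} is $N-\log_Q|C|$. A family of codes is of \textit{unit rate} if its rates tend to one.

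The standard example is the binary code with parity-check matrix $A(\Gamma)+I$, in which every bit is the sum of the neighboring bits. Its redundancy is the $\F_2$-rank of $A(\Gamma)+I$. This rank is $1$ for a complete graph, so large cliques make high rates easy. The question of interest is how small the redundancy can be when $\Gamma$ has no triangle. There is one evident obstruction. The symbols on an independent set are determined by the remaining symbols, and a triangle-free graph always has an independent set of at least $\sqrt N-1$ vertices.

The known constructions are far from this limit. It was once conjectured that the rate cannot exceed $1/2$ \cite{CM}; counterexamples were found in \cite{CDR}. Barg and Z\'emor \cite{BZ} reached the rate $3/4$ with Cayley graphs on binary vector spaces, and they asked whether their BCH family is of unit rate. Other families of unit rate were obtained in \cite{BSY,HX}. It was also observed in \cite{BSY} that a minrank bound of Golovnev and Haviv \cite{GH} gives redundancy $O(N^{0.92})$. Deng, Huang, Weng and Xiang \cite{DHWX} answered the question of Barg and Z\'emor: the BCH code of length $N=4^m$ has redundancy $O((2+\sqrt2)^m)=O(N^{0.886})$.

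Recently, Zabokritskiy \cite{Zab} showed that the redundancy of the BCH family is $\Theta((1+\sqrt5)^m)$, which is about $N^{0.847}$. A smaller exponent therefore requires different graphs. To our knowledge, the smallest one so far is due to Lu, Wu and Zhou \cite{LWZ}. Answering a question of Beniamini, Linial and Shraibman \cite{BLS}, they constructed triangle-free graphs for which $A(\Gamma)+I$ has rank $O(N^{3/4})$ over every field.

In this paper, we determine the optimal exponent. We construct connected triangle-free graphs of every large order $N$ with storage codes of redundancy at most
\[
\sqrt N\,\exp\Bigl(O\bigl(\sqrt{\ln N\ln\ln N}\bigr)\Bigr)=N^{1/2+o(1)}
\]
over every alphabet (Theorem \ref{main}). We then generalize the construction so that $A(\Gamma)+I$ has rank $N^{1/2+o(1)}$ over every field (Corollary \ref{allfields}). For Cayley graphs on binary vector spaces, the class that contains the BCH family, we lower the redundancy to $3N^{2/3}$ (Theorem \ref{cayley}). As a by-product, we obtain an explicit construction for the Ramsey bound $R(3,k)\geq k^{2-o(1)}$ (Corollary \ref{ramsey}).

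\section{The paraboloid family is of optimal exponent}

\subsection{An upper bound}
\label{upper_section}

Unless a field is indicated, the rank of an integer matrix is taken over $\mathbb{Q}$. We write $[\mathcal P]$ for the number that is $1$ if the statement $\mathcal P$ holds and $0$ otherwise. The following standard lemma relates ranks, codes and independent sets.

\begin{lemma}
\label{basic}
Let $\Gamma$ be a graph of order $N$, let $H$ be one of the matrices $I\pm A(\Gamma)$, and let $r=\rank H$. Let $Q\geq2$ be an integer.
\begin{enumerate}[\rm(1)]
\item The rank of $H$ over any field is at most $r$.
\item The set $\{c\in\Z_Q^N\mid Hc=0\}$ is a storage code on $\Gamma$ of redundancy at most $r$.
\item Every storage code on $\Gamma$ has redundancy at least $\alpha(\Gamma)$. In particular, $\alpha(\Gamma)\leq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The rows of $H$ generate a free abelian group of rank $r$. Hence $H=XY$ for integer matrices $X$ and $Y$ of sizes $N\times r$ and $r\times N$, which gives (1). The set in (2) contains the kernel of $Y\colon\Z_Q^N\to\Z_Q^r$, so it has at least $Q^{N-r}$ elements. It is a storage code because row $v$ of $H$ expresses $c_v$ through the neighbors of $v$. For (3), a codeword is determined by its restriction to the complement of a largest independent set, so there are at most $Q^{N-\alpha(\Gamma)}$ codewords.
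\end{proof}

Our plan is to start from a disjoint union of cliques, for which $A+I$ has small rank, and to cut the cliques into complete bipartite pieces. We then collect many pieces, taken from different cliques, inside one large complete bipartite graph. Exchanging the edges of the pieces for the other edges of this large graph destroys the old triangles at a small cost in rank. The collections have to be chosen so that no new triangles appear.

For this last step we use the convexity argument of Behrend \cite{Beh}, in the way it is used to build triangle-free linear hypergraphs in \cite{RS,EFR}. Mubayi and Verstra\"ete \cite{MV} placed random blow-ups on such hypergraphs and obtained, in particular, triangle-free graphs with independence number $N^{1/2+o(1)}$. That construction is the closest one to ours that we know. The new feature here is a nested, deterministic choice of the bipartite pieces, which controls the rank and not only the independence number.

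Fix integers $d\geq2$ and $m\geq1$. Put $q=2^m$ and $W=d^2m$, and define
\[
G=\Z_{Wq}^{\,d}\times\Z_{dWq^2},\qquad B=\{0,1,\ldots,q-1\}^d,\qquad V=G\times B.
\]
The elements of $V$ will be the vertices. Throughout, $x$, $y$ and $z$ stand for $(a,b)$, $(a',b')$ and $(a'',b'')$, and the entries $b_1,\ldots,b_d$ of $b$ are regarded as integers.

\begin{definition}
A \textit{weight} is a function $w\colon\{1,\ldots,d\}\to\{0,1,\ldots,W\}$. We write $w\leq w'$ if $w(\tau)\leq w'(\tau)$ for all $\tau$. For a weight $w$ and $b\in B$, let
\[
\varphi_w(b)=\Bigl(w(1)b_1,\ \ldots,\ w(d)b_d,\ \sum_{\tau=1}^d w(\tau)b_\tau^2\Bigr)\in G.
\]
The \textit{$w$-label} of the vertex $x=(a,b)$ is $\lambda_w(x)=a+\varphi_w(b)$.
\end{definition}

We call the integers $j=1,\ldots,dm$ \textit{levels}, and write each of them as
\[
j=(t_j-1)m+e_j+1,\qquad 1\leq t_j\leq d,\quad 0\leq e_j\leq m-1.
\]
Note that $t_j$ is nondecreasing in $j$, and that
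\begin{equation}
\label{levelsum}
\sum_{j=1}^{dm}2^{e_j+1}=2d(q-1).
\end{equation}
To the level $j$ we attach a weight $w_j$ and a symmetric function $\sigma_j$ on $V\times V$:
\[
w_j(\tau)=\begin{cases} j,&\text{if }\tau<t_j,\\ 0,&\text{if }\tau\geq t_j,\end{cases}
\qquad
\sigma_j(x,y)=\bigl[\,b_{t_j}-b'_{t_j}\equiv 2^{e_j}\pmod{2^{e_j+1}}\,\bigr].
\]
If $\sigma_j(x,y)=1$, then the binary expansions of $b_{t_j}$ and $b'_{t_j}$ differ in the place of $2^{e_j}$. So the pairs with $\sigma_j(x,y)=1$ form a bipartite graph.

\begin{definition}
\label{defgraph}
Two vertices $x,y\in V$ are \textit{joined at level $j$} if
\begin{enumerate}[(i)]
\item $\lambda_{w_j}(x)=\lambda_{w_j}(y)$;
\item $\sigma_j(x,y)=1$;
\item $b_\tau\neq b'_\tau$ for some $\tau<t_j$.
\end{enumerate}
The graph $\Gamma_{d,m}$ has vertex set $V$, and its edges are the pairs that are joined at some level. We call these graphs, with their storage codes, the \textit{paraboloid family}.
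\end{definition}

The next theorem is proved in Subsection \ref{proof_section}.

\begin{theorem}
\label{family}
The graph $\Gamma_{d,m}$ is triangle-free and has $q^d|G|$ vertices, where $|G|=dW^{d+1}q^{d+2}$. Moreover,
\[
\rank\bigl(I-A(\Gamma_{d,m})\bigr)\leq 2dq\,|G|.
\]
\end{theorem}

When $d$ is fixed and $m\to\infty$, the order is $q^{2d+2+o(1)}$ and the rank is at most $q^{d+3+o(1)}$. Letting $d$ grow gives our main result, which is proved in Subsection \ref{ambient_section}. Let $\rho_Q(N)$ be the least redundancy of a storage code, linear or not, over an alphabet of size $Q$ on a connected triangle-free graph of order $N$.

\begin{theorem}
\label{main}
There is an absolute constant $c$ such that, for every sufficiently large $N$, some connected triangle-free graph $\Gamma$ of order $N$ satisfies
\[
\rank\bigl(I-A(\Gamma)\bigr)\leq \sqrt N\exp\bigl(c\sqrt{\ln N\ln\ln N}\bigr).
\]
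The binary code with parity-check matrix $A(\Gamma)+I$ has rate $1-N^{-1/2+o(1)}$. Uniformly in $Q\geq2$, we have
\[
\Bigl(\frac1{\sqrt2}-o(1)\Bigr)\sqrt{N\ln N}\ \leq\ \rho_Q(N)\ \leq\ \sqrt N\exp\bigl(c\sqrt{\ln N\ln\ln N}\bigr).
\]
\end{theorem}

\subsection{Proof of Theorem \ref{family}}
\label{proof_section}

We begin with the convexity argument. It is stated for arbitrary weights because it will be needed again in Section \ref{general_section}.

\begin{lemma}
\label{convex}
Let $w\leq w'\leq w''$ be weights, and let $x,y,z\in V$, not necessarily distinct, satisfy
\[
\lambda_w(x)=\lambda_w(y),\qquad \lambda_{w'}(y)=\lambda_{w'}(z),\qquad \lambda_{w''}(x)=\lambda_{w''}(z).
\]
Then $b'_\tau=b_\tau$ whenever $w(\tau)<w'(\tau)$, and $b''_\tau=b_\tau$ whenever $w'(\tau)<w''(\tau)$.
\end{lemma}

\begin{proof}
Put $p=w'-w$ and $s=w''-w'$. Then $p$, $s$ and $p+s$ are weights. The three hypotheses give
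\[
\lambda_{w''}(x)-\lambda_w(x)=\bigl(\lambda_{w'}(y)-\lambda_w(y)\bigr)+\bigl(\lambda_{w''}(z)-\lambda_{w'}(z)\bigr).
\]
Since $\varphi_w$ is additive in $w$, this says that $\varphi_{p+s}(b)=\varphi_p(b')+\varphi_s(b'')$ in $G$. Write $p_\tau=p(\tau)$ and $s_\tau=s(\tau)$. In coordinates, we have
\begin{align}
(p_\tau+s_\tau)b_\tau&=p_\tau b'_\tau+s_\tau b''_\tau\qquad(1\leq\tau\leq d),\label{linear}\\
\sum_\tau(p_\tau+s_\tau)b_\tau^2&=\sum_\tau\bigl(p_\tau (b'_\tau)^2+s_\tau (b''_\tau)^2\bigr),\label{quadratic}
\end{align}
modulo $Wq$ and $dWq^2$ respectively. Both sides of \eqref{linear} lie between $0$ and $W(q-1)$, and both sides of \eqref{quadratic} lie between $0$ and $dW(q-1)^2$. So these are equalities of integers. Using first \eqref{linear} and then \eqref{quadratic}, we obtain
\[
\sum_\tau\bigl(p_\tau(b'_\tau-b_\tau)^2+s_\tau(b''_\tau-b_\tau)^2\bigr)
=\sum_\tau\bigl(p_\tau(b'_\tau)^2+s_\tau(b''_\tau)^2-(p_\tau+s_\tau)b_\tau^2\bigr)=0.
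\]
Every term on the left is nonnegative, so every term is zero.
\end{proof}

\begin{proposition}
\label{criterion}
Let $v_1\leq v_2\leq\cdots\leq v_n$ be weights, and let $\Lambda_1,\ldots,\Lambda_n$ be bipartite graphs on $V$. Suppose that, for each $i$, every edge $xy$ of $\Lambda_i$ has the following properties:
\begin{enumerate}[\rm(a)]
\item $\lambda_{v_i}(x)=\lambda_{v_i}(y)$;
\item there is a position $\tau$ such that $b_\tau\neq b'_\tau$ and $v_j(\tau)\neq v_i(\tau)$ for all $j\neq i$.
\end{enumerate}
Then the graphs $\Lambda_i$ are pairwise edge-disjoint, and their union is triangle-free.
\end{proposition}

\begin{proof}
Suppose that $xy$ is an edge of both $\Lambda_i$ and $\Lambda_j$, where $i<j$. Apply Lemma \ref{convex} with the weights $v_i\leq v_j\leq v_j$ and with $z=y$. It shows that $b_\tau=b'_\tau$ whenever $v_i(\tau)\neq v_j(\tau)$, which contradicts (b).

Now suppose that the union contains a triangle. We can name its vertices so that $xy\in\Lambda_i$, $yz\in\Lambda_j$ and $xz\in\Lambda_k$ with $i\leq j\leq k$. Apply Lemma \ref{convex} with the weights $v_i\leq v_j\leq v_k$. If $i<j$, its first conclusion contradicts (b) for the edge $xy$. If $j<k$, its second conclusion contradicts (b) for the edge $xz$. Hence $i=j=k$, which is impossible because $\Lambda_i$ is bipartite.
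\end{proof}

Next we cut the cliques into pieces. Define matrices indexed by $V\times V$ by
\[
P(x,y)=[a=a'],\qquad K_j(x,y)=[a=a']\cdot[b_\tau=b'_\tau\text{ for all }\tau<t_j]\cdot\sigma_j(x,y).
\]
The matrix $P$ has rank $|G|$.

\begin{lemma}
\label{pieces}
We have $\sum_{j=1}^{dm}K_j=P-I$.
\end{lemma}

\begin{proof}
Both sides vanish at $(x,y)$ if $a\neq a'$ or $x=y$. So assume that $a=a'$ and $b\neq b'$. Let $t$ be the first position where $b$ and $b'$ differ, and let $2^e$ be the largest power of $2$ dividing $b_t-b'_t$. Then $0\leq e\leq m-1$, since $0<|b_t-b'_t|<2^m$. If $t_j<t$, then $\sigma_j(x,y)=0$. If $t_j>t$, then the middle factor of $K_j(x,y)$ is $0$. If $t_j=t$, then $K_j(x,y)=[e_j=e]$. Thus exactly one level contributes $1$.
\end{proof}

We can now combine these statements.

\begin{proof}[Proof of Theorem \ref{family}]
Let $\Lambda_j$ be the graph of the pairs joined at level $j$. It is bipartite by condition (ii) of Definition \ref{defgraph}. We have $w_1\leq\cdots\leq w_{dm}$ because $t_j$ is nondecreasing. Property (a) of Proposition \ref{criterion} is condition (i). For property (b), take the position $\tau<t_j$ given by condition (iii). Then $w_j(\tau)=j$, whereas $w_i(\tau)\in\{0,i\}$ for $i\neq j$. Hence $\Gamma_{d,m}$ is triangle-free, and
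\[
A(\Gamma_{d,m})=\sum_{j}A(\Lambda_j).
\]

Let $M_j$ be the matrix given by
\[
M_j(x,y)=[\lambda_{w_j}(x)=\lambda_{w_j}(y)]\cdot\sigma_j(x,y).
\]
Its row $x$ depends only on $\lambda_{w_j}(x)\in G$ and on the residue of $b_{t_j}$ modulo $2^{e_j+1}$. Therefore $\rank M_j\leq2^{e_j+1}|G|$.

If condition (iii) holds for $x$ and $y$, then $M_j(x,y)=A(\Lambda_j)(x,y)$ and $K_j(x,y)=0$. If it fails, then $\varphi_{w_j}(b)=\varphi_{w_j}(b')$, so the two labels agree exactly when $a=a'$. In that case $M_j(x,y)=K_j(x,y)$ and $A(\Lambda_j)(x,y)=0$. Thus $M_j=A(\Lambda_j)+K_j$. Summing over $j$ and using Lemma \ref{pieces}, we get
\[
I-A(\Gamma_{d,m})=P-\sum_{j=1}^{dm}M_j.
\]
By \eqref{levelsum}, the right side has rank at most $|G|\bigl(1+2d(q-1)\bigr)\leq2dq|G|$.
\end{proof}

\subsection{The ambient graphs of the paraboloid family}
\label{ambient_section}

The graphs $\Gamma_{d,m}$ have special orders, and they are not connected. Both defects can be removed at the cost of a factor $2$ in the rank.

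\begin{lemma}
\label{connect}
Let $\eta\in\{1,-1\}$, and let $\Gamma_0$ be a triangle-free graph with at least $N$ vertices such that $\rank(I+\eta A(\Gamma_0))\leq r$. Then there is a connected triangle-free graph $\Gamma$ of order $N$ such that $\rank(I+\eta A(\Gamma))\leq2r$.
\end{lemma}

\begin{proof}
Let $\Gamma_1$ be an induced subgraph of $\Gamma_0$ of order $N$. Then $I+\eta A(\Gamma_1)$ is a submatrix of $I+\eta A(\Gamma_0)$, so its rank is at most $r$. Choose one vertex in each component of $\Gamma_1$. The chosen vertices are independent, so there are at most $r$ of them by Lemma \ref{basic}. Add a path through them. The resulting graph $\Gamma$ is connected. Each new edge is a bridge, and so it lies in no triangle. At most $r$ rows of the matrix have changed, which raises the rank by at most $r$.
\end{proof}

\begin{lemma}
\label{parameters}
For every sufficiently large $N$, one can choose $d$ and $m$ so that $|V|\geq N$ and
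\[
4d^2q^2|G|\leq\sqrt N\exp\bigl(c\sqrt{\ln N\ln\ln N}\bigr),
\]
where $c$ is an absolute constant.
\end{lemma}

\begin{proof}
Put $n=\log_2N$, and take
\[
d=\Bigl\lceil\sqrt{n/\log_2n}\,\Bigr\rceil,\qquad m=\Bigl\lceil\frac n{2d}\Bigr\rceil.
\]
Then $n/2\leq dm\leq n/2+d$. It follows that $|V|\geq q^{2d}\geq N$ and $q^d\leq2^d\sqrt N$. Therefore
\[
4d^2q^2|G|=4d^3W^{d+1}q^4\cdot q^d\leq\bigl(4d^3\,2^d\,W^{d+1}\,2^{4m}\bigr)\sqrt N.
\]
For large $n$ we have $W=d^2m\leq n^2$. So the logarithm of the factor in parentheses is $O(d\log n+m)=O(\sqrt{n\log n})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $d$ and $m$ as in Lemma \ref{parameters}. By Theorem \ref{family} and Lemma \ref{connect}, there is a connected triangle-free graph $\Gamma$ of order $N$ with $\rank(I-A(\Gamma))\leq4dq|G|$. This proves the first assertion. The upper bound on $\rho_Q(N)$ follows from Lemma \ref{basic}(2).

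A theorem of Shearer \cite{She} implies that every triangle-free graph of order $N$ has an independent set of size at least $(1/\sqrt2-o(1))\sqrt{N\ln N}$. By Lemma \ref{basic}(3), this gives the lower bound. Finally, $I-A(\Gamma)$ and $A(\Gamma)+I$ agree modulo $2$. Hence the redundancy of the binary code with parity-check matrix $A(\Gamma)+I$ lies between the two bounds, and it equals $N^{1/2+o(1)}$.
\end{proof}

\begin{remark}
The exponent does not depend on Shearer's theorem. In a triangle-free graph of maximum degree $\Delta$, neighborhoods are independent, so $\alpha\geq\Delta$. A greedy choice gives $\alpha\geq N/(\Delta+1)$. Thus $\alpha(\alpha+1)\geq N$.
\end{remark}

\section{The generalized paraboloid family}
\label{general_section}

Outside characteristic $2$, the matrices $I-A$ and $I+A$ may have very different ranks. The papers \cite{BLS,LWZ} concern $I+A$. In this section we show that the optimal exponent is $1/2$ for this matrix as well. In Section 2, the edges of level $j$ agreed with $-K_j$ up to a matrix of small rank. We now need edges that agree with $+K_j$, and we get them from a telescoping sum.

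We keep the notation of Section 2. For a level $j$ and an integer $k$ with $1\leq k<t_j$, define the weight
\[
w_{j,k}(\tau)=\begin{cases}(j-1)d+\max(k,\tau),&\text{if }\tau<t_j,\\ 0,&\text{if }\tau\geq t_j.\end{cases}
\]
Its nonzero values lie strictly between $(j-1)d$ and $jd$, and $jd\leq W$. Put
\begin{align*}
\Phi_{j,k}(x,y)&=[\lambda_{w_{j,k}}(x)=\lambda_{w_{j,k}}(y)]\cdot\sigma_j(x,y),\\
\delta_k(x,y)&=[b_k=b'_k],\\
\varepsilon_k(x,y)&=[b_\tau=b'_\tau\text{ for all }\tau\leq k].
\end{align*}
In this section, products of these functions are taken pointwise, and functions on $V\times V$ are regarded as matrices.

\begin{definition}
For $2\leq k<t_j$, let $\Lambda_{j,k}$ be the graph on $V$ with adjacency matrix
\[
E_{j,k}=\Phi_{j,k}\,(1-\varepsilon_{k-1})(1-\delta_k).
\]
The graph $\Gamma'_{d,m}$ is the union of all the graphs $\Lambda_{j,k}$.
\end{definition}

\begin{proposition}
\label{general_free}
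The graphs $\Lambda_{j,k}$ are pairwise edge-disjoint, and $\Gamma'_{d,m}$ is triangle-free.
\end{proposition}

\begin{proof}
We check the hypotheses of Proposition \ref{criterion}, with the pairs $(j,k)$ in lexicographic order. For fixed $j$, the weight $w_{j,k}$ is nondecreasing in $k$. If $j<j'$ and $\tau<t_j$, then $\tau<t_{j'}$ and $w_{j,k}(\tau)<jd<w_{j',k'}(\tau)$. If $\tau\geq t_j$, then $w_{j,k}(\tau)=0$. So the weights form a chain. The factor $\Phi_{j,k}$ shows that $\Lambda_{j,k}$ is bipartite and has property (a).

Let $xy$ be an edge of $\Lambda_{j,k}$. Since $\varepsilon_{k-1}(x,y)=0$, there is a position $\tau<k$ with $b_\tau\neq b'_\tau$. At this position, $w_{j,k}(\tau)=(j-1)d+k$. No weight $w_{j',k'}$ with $j'\neq j$ takes this value. For $k'\neq k$ we have $\max(k',\tau)\neq k$, because $\tau<k$. Hence $w_{j,k'}(\tau)\neq w_{j,k}(\tau)$, and property (b) holds.
\end{proof}

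\begin{lemma}
\label{telescope}
For every level $j$, the matrix $R_j=\bigl(\sum_{2\leq k<t_j}E_{j,k}\bigr)-K_j$ has rank at most $2^{e_j+1}dq|G|$.
\end{lemma}

\begin{proof}
Write $t=t_j$ and $e=e_j$. If $t=1$, then $R_j=-K_j$. Its row $x$ depends only on $a$ and on $b_1$ modulo $2^{e+1}$, so the bound holds. Assume that $t\geq2$, and put
\[
F_k=\Phi_{j,k}\,\varepsilon_k,\qquad T_k=\Phi_{j,k}\,(1-\delta_k)\qquad(1\leq k<t).
\]

The difference $\varphi_w(b)-\varphi_w(b')$ depends only on the values of $w$ at the positions where $b$ and $b'$ differ. This has two consequences. First, $F_{t-1}=K_j$, because $w_{j,t-1}$ vanishes at all positions $\tau\geq t$. Second, for $2\leq k<t$ the weights $w_{j,k}$ and $w_{j,k-1}$ agree at all positions $\tau\geq k$, and so
\[
\Phi_{j,k}\,\varepsilon_{k-1}=\Phi_{j,k-1}\,\varepsilon_{k-1}=F_{k-1}.
\]
Since $(1-\varepsilon_{k-1})(1-\delta_k)=(1-\delta_k)-\varepsilon_{k-1}+\varepsilon_k$, we find that $E_{j,k}=T_k-F_{k-1}+F_k$. Summing over $k$ gives
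\[
R_j=-F_1+\sum_{k=2}^{t-1}T_k.
\]
Row $x$ of $T_k$ depends only on $\lambda_{w_{j,k}}(x)$, on $b_k$, and on $b_t$ modulo $2^{e+1}$. The same is true of $F_1$, with $k=1$. Thus $R_j$ is a sum of fewer than $d$ matrices, each of rank at most $2^{e+1}q|G|$.
\end{proof}

\begin{theorem}
\label{general_rank}
We have $\rank\bigl(A(\Gamma'_{d,m})+I\bigr)\leq2d^2q^2|G|$.
\end{theorem}

\begin{proof}
By Proposition \ref{general_free}, $A(\Gamma'_{d,m})$ is the sum of the matrices $E_{j,k}$. Lemma \ref{pieces} then gives
\[
A(\Gamma'_{d,m})+I=P+\sum_{j=1}^{dm}R_j.
\]
By Lemma \ref{telescope} and \eqref{levelsum}, the rank is at most $|G|\bigl(1+2d^2q(q-1)\bigr)\leq2d^2q^2|G|$.
\end{proof}

\begin{corollary}
\label{allfields}
For every sufficiently large $N$, there is a connected triangle-free graph $\Gamma$ of order $N$ such that, over every field $\mathbb K$,
\[
\rank_{\mathbb K}\bigl(A(\Gamma)+I\bigr)\leq\sqrt N\exp\bigl(c\sqrt{\ln N\ln\ln N}\bigr).
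\]
Hence, over every field, the least rank of $A+I$ among triangle-free graphs of order $N$ is $N^{1/2+o(1)}$.
\end{corollary}

\begin{proof}
Combine Proposition \ref{general_free} and Theorem \ref{general_rank} with Lemmas \ref{connect}, \ref{parameters} and \ref{basic}(1). For the lower bound, an independent set indexes an identity submatrix of $A+I$, and $\alpha\geq\sqrt N-1$.
\end{proof}

\section{The case of Cayley graphs}

The families in \cite{BZ,BSY,HX,DHWX,Zab} live on Cayley graphs of binary vector spaces. Recall that, for such a space $U$ and a set $S\subseteq U\setminus\{0\}$, the graph $\Cay{U}{S}$ joins $x,y\in U$ when $x+y\in S$. It is connected if $S$ spans $U$, and it is triangle-free if no three elements of $S$ add up to zero. The quadratic coordinate used in Section 2 does not fit this setting. However, the same cancellation can be carried out with subspaces, and it then gives the exponent $2/3$.

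Let $m\geq2$, $q=2^m$ and $U=\F_q^2\times\F_2^m$. Choose distinct one-dimensional $\F_q$-subspaces $Z_1,\ldots,Z_m$ of $\F_q^2$; there are $q+1\geq m$ to choose from. For nonzero $b\in\F_2^m$, let $\iota(b)$ be the position of the first $1$ in $b$. Define
\[
S=\bigl\{(u,b)\in U\ \big|\ b\neq0,\ u\in Z_{\iota(b)}\setminus\{0\}\bigr\}.
\]

\begin{theorem}
\label{cayley}
The graph $\Gamma=\Cay{U}{S}$ is connected and triangle-free. It has order $N=q^3$, and
\[
\rank_{\F_2}\bigl(A(\Gamma)+I\bigr)\leq3q^2-2q.
\]
So the binary code with parity-check matrix $A(\Gamma)+I$ has rate at least $1-3N^{-1/3}$.
\end{theorem}

\begin{proof}
Since $q\geq4$, every element of $Z_j$ is a sum of two nonzero elements of $Z_j$. Adding two elements of $S$ with the same second coordinate, we see that the span of $S$ contains $Z_1\times\{0\}$ and $Z_2\times\{0\}$, and hence $\F_q^2\times\{0\}$. Every nonzero $b$ occurs as a second coordinate in $S$. Thus $S$ spans $U$.

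Suppose that $(u,b)$, $(u',b')$ and $(u'',b'')$ lie in $S$ and add up to zero. Let $i$ be the least of $\iota(b),\iota(b'),\iota(b'')$. Exactly two of $b,b',b''$ have a $1$ in position $i$, so we may assume that $\iota(b)=\iota(b')=i<\iota(b'')$. Then $u''=u+u'\in Z_i\cap Z_{\iota(b'')}=\{0\}$, a contradiction.

For $T\subseteq U$, let $M_T$ be the binary matrix with entries $[x+y\in T]$. If $T$ is a coset of a subgroup of index $n$, then $M_T$ has at most $n$ distinct rows. Put
\[
T_0=\{0\}\times\F_2^m,\qquad T_j=Z_j\times\{b\neq0\mid\iota(b)=j\}\quad(1\leq j\leq m).
\]
Here $T_0$ is a subgroup of index $q^2$, and $T_j$ is a coset of a subgroup of index $2^jq$. The sets $T_1,\ldots,T_m$ partition the disjoint union $S\cup(T_0\setminus\{0\})$. Therefore $A(\Gamma)+I=\sum_{j=0}^mM_{T_j}$ over $\F_2$, and the rank is at most $q^2+q\sum_{j=1}^m2^j=3q^2-2q$.
\end{proof}

\begin{example}
The BCH code of length $2^{16}$ has redundancy $11818$ and rate $0.8196\ldots$ (see \cite{BZ,BSY}). Theorem \ref{cayley} gives a rate above $0.82$ at length $2^{12}$, and a rate above $0.908$ at length $2^{15}$.
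\end{example}

\section{A Ramsey consequence and some open cases}

Let $R(3,k)$ be the least $N$ such that every graph of order $N$ contains a triangle or an independent set of size $k$. Its order of magnitude is $k^2/\log k$ \cite{Kim,She}, but the proofs of the lower bound are probabilistic. To our knowledge, the best explicit lower bound has been $\Omega(k^{3/2})$, due to Alon \cite{Alon}. Bounding independent sets by a rank is a classical method; see \cite{CPR,IM} for its use in explicit Ramsey constructions. Here it gives the following.

\begin{corollary}
\label{ramsey}
For every sufficiently large $N$, there is a triangle-free graph of order $N$ with independence number at most $\sqrt N\exp(c\sqrt{\ln N\ln\ln N})$, in which adjacency can be decided deterministically in time polynomial in $\log N$. This is an explicit construction for the bound $R(3,k)\geq k^{2-o(1)}$.
\end{corollary}

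\begin{proof}
Choose $d$ and $m$ as in Lemma \ref{parameters}, and take the subgraph of $\Gamma_{d,m}$ induced by the first $N$ vertices in lexicographic order. Theorem \ref{family} and Lemma \ref{basic}(3) bound its independence number. Testing adjacency means checking Definition \ref{defgraph} at $dm=O(\log N)$ levels, and each check involves $O(d)$ operations on integers with $O(\log N)$ bits.
\end{proof}

Two questions are left unanswered. First, Theorem \ref{main} determines the exponent of $\rho_Q(N)$ but not its order of magnitude. We do not know whether the factor $\exp(c\sqrt{\ln N\ln\ln N})$ can be replaced by a power of $\ln N$. Second, for Cayley graphs on binary vector spaces, our results only place the optimal exponent between $1/2$ and $2/3$.

\end{document}
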